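\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{lemA}{Lemma A.1}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\title[Edge universality for the planar Coulomb gas]{Edge universality for the planar Coulomb gas near the determinantal temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
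We study the planar Coulomb gas in a real-analytic potential near a boundary point of its droplet. At inverse temperature $\beta=2$, the random normal matrix case, the rescaled process is known to have a universal limit. We prove that a scaling limit exists and is independent of the potential for all $\beta$ sufficiently close to $2$, on both sides, and that it depends analytically on $\beta$.
\end{abstract}

\maketitle

The eigenvalues of a random normal matrix form a Coulomb gas at inverse temperature $\beta=2$. They fill a compact set, the droplet, and their macroscopic fluctuations are Gaussian up to its boundary \cite{AHM}. On the scale of the interparticle distance the boundary looks the same for all potentials \cite{HW}. The first fact is now known at every temperature \cite{LS}. The second has depended on the determinantal structure. For $\beta\ne2$, as far as we know, even the existence of a boundary scaling limit has been open, also for the quadratic potential.

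Here we prove existence and universality of this limit for $\beta$ in an interval around $2$.

We write the change of temperature as a local perturbation of the determinant of a Dirac operator. Its Green function decays only like the inverse distance along the boundary, which is too slow for the usual fermionic cluster expansion. We use instead a convexity argument which needs only a bound for the operator norm.

\subsection*{General notation}
We write $\mathcal C\sigma=\sigma*\frac1{\pi z}$ for the Cauchy transform and $\Delta=4\partial\bp$. The expression $(\nabla f)^2=f_x^2+f_y^2$ involves no conjugation. Constants $c,C>0$ never depend on $n$, which is assumed large. The symbol $\ev_0$ denotes evaluation at the origin.

\section{The Coulomb gas at the edge}

\subsection{The gas and its droplet}
Let $Q$ be lower semicontinuous on $\C$, with $\liminf_{\lambda\to\infty}Q(\lambda)/\log|\lambda|>1$. The gas is the probability measure on $\C^n$ with density proportional to
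\[
\prod_{j<k}|\lambda_j-\lambda_k|^\beta\,e^{-\beta n\sum_jQ(\lambda_j)}.
\]
Let $\check Q$ be the largest subharmonic minorant of $Q$ which is $\log|\lambda|+O(1)$ at infinity. The equilibrium measure is $\Delta\check Q/2\pi$, and its support is the droplet $S$.

\subsection{Assumptions on the potential}
We assume the following.
\begin{itemize}
\item[(A1)] $Q$ is real analytic near $S$.
\item[(A2)] $\Delta Q>0$ on $S$.
\item[(A3)] $\partial S$ is a regular analytic Jordan curve.
\item[(A4)] $Q>\check Q$ outside $S$.
\end{itemize}

\subsection{Main results}
Fix $p\in\partial S$, with outer unit normal $\mathbf n\in\C$, and put
\begin{equation}\label{scale}
z=\sqrt{n\Delta Q(p)/2\pi}\;\bar{\mathbf n}\,(\lambda-p),\qquad \Xi_n=\sum_j\delta_{z_j}.
\end{equation}

\begin{thm}\label{T1}
There are $\eps_0>0$ and point processes $\mathrm{Edge}_\beta$, $|\beta-2|<\eps_0$, with the following property. For every $Q$ satisfying (A1)--(A4) there is $\eps_Q\in(0,\eps_0]$ such that, for all real $\beta$ with $|\beta-2|<\eps_Q$ and all $p\in\partial S$,
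\[
\Xi_n\to\mathrm{Edge}_\beta\qquad\text{in distribution.}
\]
\end{thm}

\begin{thm}\label{T2}
Let $\Xi$ have law $\mathrm{Edge}_\beta$ and let $g\in C_c(\C)$. Then $\E\,e^{\Xi(g)}$ and all moments of $\Xi(g)$ extend holomorphically to the complex disc $|\beta-2|<\eps_0$.
\end{thm}

\subsection{Derivation of Theorems \ref{T1} and \ref{T2}}
In Section \ref{cells} we define a set $\Sigma'$ which contains the image under \eqref{scale} of a fixed neighbourhood of $S$. Let $\mathcal L_n(\beta,g)$ be the expectation of $e^{\Xi_n(g)}$ for the gas confined to $\Sigma'$. It is a quotient of two integrals, which also make sense for complex $\beta$ and $g$.

\begin{thm}\label{T3}
There is $\eps_Q>0$ such that, on the disc $|\beta-2|<\eps_Q$, the functions $\mathcal L_n(\beta,g)$ are holomorphic, are bounded in terms of $\|g\|_\infty$ and the support of $g$, and converge as $n\to\infty$. The germ of the limit at $\beta=2$ does not depend on $Q$ or $p$.
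\end{thm}

For real $\beta$, all particles lie in any fixed neighbourhood of $S$ with probability tending to one \cite{A}. The confinement therefore does not affect limits in distribution. Theorem \ref{T3} gives tightness and convergence of Laplace functionals. Define $\mathrm{Edge}_\beta$ and $\eps_0$ by means of $Q=|\lambda|^2$. The identity theorem now gives Theorem \ref{T1}. Theorem \ref{T2} follows from Vitali's theorem, applied to $\mathcal L_n(\beta,sg)$ as a function of $(\beta,s)$.

\subsection{Comments}

\subsubsection*{(a) Related work}
The process $\mathrm{Edge}_2$ is determinantal, with the complementary error function kernel. Its universality was studied through Ward's equation in \cite{AKM} and proved by Hedenmalm and Wennman \cite{HW}; see also \cite{CW}. For general $\beta$, Gaussian fluctuations were established in \cite{LS,BBNY}, and bulk local laws and subsequential limits in \cite{AS}. Boursier and Lebl\'e \cite{BL} have recently established a fluid phase at high temperature.

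The first-order correction in $\beta-2$ was computed by Jancovici \cite{J} in the bulk. Can, Forrester, T\'ellez and Wiegmann \cite{CFTW} computed it for the edge density in a quadratic potential. Our theorems show that the expansion at the edge converges and is universal.

\subsubsection*{(b) The range of $\beta$}
The result is perturbative. The number $\eps_Q$ is not explicit, and we have not shown that it can be chosen independently of $Q$. We make no claim at the Laughlin values $\beta=4,6,\dots$.

\subsubsection*{(c) Sources of the method}
Trading a change of temperature for a local interaction of fermionic currents is Coleman's correspondence; see \cite{BFM,BW} for the two-component gas. Lemma \ref{tau} is a form of the cocycle identity for the tau functions of Segal and Wilson \cite{SW}. Lemma \ref{field} uses an atomic decomposition in the manner of \cite{CR}. Lemma \ref{convex} is related to the contraction method of Asano and Ruelle \cite{R}. The harmonic extension across the boundary plays the same role as in \cite{AHM}.

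\subsubsection*{(d) Organization of the paper}
Section 2 introduces a Fredholm determinant depending on local parameters, and Section 3 estimates it. In Section 4 we recover the gas at inverse temperature $\beta$ from this determinant. Section 5 completes the proof, using a classical lemma proved in the appendix.

\section{Determinant identities}

\subsection{Coordinates and cells}\label{cells}
We work in the variable $z$. Let $\Sigma$ be the rescaled droplet and $d=\dist(\cdot,\Sigma)$. Write $Q_n$ and $\phi$ for $nQ$ and $n\check Q$. Put $\zeta=Q_n-\phi$ and $\mu=\Delta\phi/2\pi$.

Let $\Phi$ map the exterior of $\Sigma$ conformally onto $\{|\cdot|>1\}$, with $\Phi(\infty)=\infty$ and $\Phi(0)=1$. Set
\[
\eta=L\log\Phi\in\C/2\pi iL\mathbb Z,\qquad t=\re\eta,
\]
where $L\asymp\sqrt n$ is chosen so that $\eta'(0)=1$. Let $e^{\cQ}$ be a holomorphic function outside $\Sigma$ of modulus $e^\phi$; it grows like $z^n$.

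By (A1)--(A3), for some $c_1>0$, both functions continue to the collar $|t|<3c_1L$. There $\eta$ is bi-Lipschitz, and $\zeta\asymp d^2$. We put $t=-\infty$ in the rest of $\Sigma$. As $n\to\infty$,
\begin{equation}\label{flat}
\eta\to z,\qquad Q_n-\re\cQ\to\pi(\re z)^2\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}

Fix a small irrational $c_0>0$. Consider the dyadic squares which have side $1$, or have a larger side not exceeding $c_0d(\text{centre})$. The \emph{cells} are the maximal such squares that meet $\{t\le c_1L\}$. Their union is $\Sigma'$, and we put $\Sigma''=\{t\le2c_1L\}$. In any bounded region the cells are eventually independent of $n$, and they do not depend on $Q$.

A cell $x$ has centre $c_x$ and side $\ell_x\asymp1+d(c_x)$. Put $r_{xy}=\ell_x+\ell_y+|c_x-c_y|$. A cell is \emph{large} if $\ell_x\ge\ell_*$ and \emph{small} otherwise; the constant $\ell_*$ is chosen in Section 3. Finally, let $w_1=e^{-2Q_n}1_{\Sigma'}$, and let $w$ equal $w_1$ on small cells and $0$ elsewhere.

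\subsection{The Dirac system}
With $\omega=(1+d)^{-3}$, put
\[
\cX=L^2(\Sigma'',e^{-2\phi}\omega),\qquad \cY=L^2(\Sigma'',e^{-2\phi}\omega^{-1}).
\]
A \emph{section} is a function $\psi=O(z^{n-1})$ on $\C$ with $\bp\psi\in\cY$, so that $\psi$ is holomorphic off $\Sigma''$. The holomorphic sections form the space $\mathcal P$ of polynomials of degree less than $n$.

A \emph{system} consists of bounded operators $A,A^\sharp:\cX\to\cY$ and a bounded sesquilinear form $M$ on $\cX$. Put $\mathfrak b(\psi,\psi^\sharp)=\int w\psi\overline{\psi^\sharp}+M(\psi,\psi^\sharp)$. Given $\sigma\in\cY$ and a bounded antilinear functional $\sigma^\sharp$ on $\cX$, we seek a section $\psi$ and $\chi\in\cY^*=L^2(\Sigma'',e^{2\phi}\omega)$ such that
\begin{equation}\label{dirac}
(\bp-A)\psi=\sigma,\qquad
\mathfrak b(\psi,\psi^\sharp)+\int\chi\,\overline{(\bp-A^\sharp)\psi^\sharp}=\sigma^\sharp(\psi^\sharp)
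\end{equation}
for all sections $\psi^\sharp$. Write the left side as $(\mathcal D+\mathbf V)(\psi,\chi)$, where $\mathcal D$ corresponds to $A=A^\sharp=M=0$.

\begin{lem}\label{inv}
(a) $\mathcal D^{-1}$ exists and is bounded into $\cX\oplus\cY^*$, uniformly in $n$ and $\ell_*$.

(b) If a section $\psi$ is holomorphic on a large cell $x$, then
\[
|e^{-\cQ}\psi(z)|\le C\ell_x^{-1/2}(\|\psi\|_\cX+\|\bp\psi\|_\cY),\qquad |z-c_x|\le\ell_x/4 .
\]
\end{lem}

\begin{proof}
Let $b(t)$ be smooth, equal to $(1+t)^{-1}$ for $t\ge0$ and constant for $t\le-1$. For small $c>0$, the function $\phi+cb(t)$ is subharmonic, with Laplacian $\gtrsim\omega$ on $\Sigma''$. H\"ormander's estimate \cite{H} gives a right inverse $G$ of $\bp$ with $\int|G\sigma|^2e^{-2\phi}\le C\|\sigma\|_\cY^2$. In particular $G\sigma$ is a section.

For $v\in\mathcal P$, the function $e^{-\cQ}v$ is holomorphic outside $\Sigma$, including at infinity. Its quadratic means on the level curves of $t$ therefore decrease, and so $\|v\|_\cX^2\asymp\int|v|^2w$. Now put $\psi=G\sigma+v$. Testing \eqref{dirac} with $\psi^\sharp\in\mathcal P$ determines and bounds $v$. Testing with $\psi^\sharp\in G\cY$ then determines and bounds $\chi$.

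For (b), let $\varkappa(t)$ be a cutoff equal to $0$ for $t\le1$ and $1$ for $t\ge2$. The function $\varkappa e^{-\cQ}\psi$ is the Cauchy transform of its $\bp$-derivative. Apply the Cauchy--Schwarz inequality and
\begin{equation}\label{hardy}
\int_{\Sigma''\cap\{t>1\}}\frac{\omega(z)\,d^2z}{(\ell_x+|z-c_x|)^2}\le\frac C{\ell_x}.\qedhere
\end{equation}
\end{proof}

Suppose that the system is small, or compact. Then $\bp-A$ and $\bp-A^\sharp$ have index $n$. Problem \eqref{dirac} is uniquely solvable exactly when their kernels $\mathcal K,\mathcal K^\sharp$ have dimension $n$ and are paired nondegenerately by $\mathfrak b$. In that case $\psi$ is determined by the first equation together with the second one for $\psi^\sharp\in\mathcal K^\sharp$.

\subsection{Local perturbations}
For a large cell put $q_x=\cQ$. For a small cell put
\[
q_x(z)=Q_n(c_x)+2\partial Q_n(c_x)(z-c_x)+\partial^2Q_n(c_x)(z-c_x)^2.
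\]
Let $D_x$ be the disc of radius $\ell_x/100$ about $c_x$, and let $C_x$ be the concentric circle of half that radius. Let $\vartheta_x$ be a radial cutoff, of a fixed shape, which vanishes on and inside $C_x$ and equals $1$ off $D_x$. We write $L^2(C_x)=H_+\oplus H_-$ for the Hardy decomposition, with projections $\Pi_\pm$; functions in $H_-$ vanish at infinity.

Let $U_x^0\subset U_x$ be the dilates of the cell by $1.05$ and $1.1$. They meet no $D_y$ with $y\ne x$. Let $\mathcal H_x$ be the Bergman space of $U_x^0$, with squared norm $\ell_x^{-1}\int|h|^2$.

If $\psi$ is holomorphic in $U_x\setminus D_x$, then $e^{-q_x}\psi=h+s$ there, where $h$ is holomorphic in $U_x$ and $s$ is the principal part. Averaging Cauchy integrals over contours in $U_x\setminus U_x^0$ gives a bounded operator $\Pi_x$, from $L^2(U_x)$ to $\mathcal H_x$, with $\Pi_x\psi=h$.

Given trace class operators $R_x,R_x^\sharp:\mathcal H_x\to H_-$ and trace class forms $M_x$ on $\mathcal H_x$, define a system by
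\[
A\psi=\sum_xe^{q_x}(\bp\vartheta_x)R_x\Pi_x\psi,\qquad
M(\psi,\psi^\sharp)=\sum_xM_x(\Pi_x\psi,\Pi_x\psi^\sharp),
\]
and similarly for $A^\sharp$. Thus $\psi\in\mathcal K$ means that $\psi=e^{q_x}(h+\vartheta_xR_xh)$ in each $U_x$. Put
\[
\cZ=\det(1+\mathcal D^{-1}\mathbf V).
\]
This is an entire function of the $R_x$, $(R_x^\sharp)^*$ and $M_x$. It is affine along every rank one direction in any one of these variables. We call functions with these two properties \emph{rank-affine}.

Let $v_1,\dots,v_n$ be an orthonormal basis of $\mathcal P\subset L^2(w)$. The factorization $\bp-A=\bp(1-\mathcal CA)$ reduces \eqref{dirac} to the case $A=A^\sharp=0$, in which $\psi$ ranges over $\mathcal P$. Hence
\begin{equation}\label{schur}
\cZ=\det(1-\mathcal CA)\,\overline{\det(1-\mathcal CA^\sharp)}\,
\det\big(\mathfrak b(\psi_i,\psi_j^\sharp)\big),
\end{equation}
where $\psi_i=(1-\mathcal CA)^{-1}v_i$ and $\psi_j^\sharp=(1-\mathcal CA^\sharp)^{-1}v_j$, whenever these inverses exist.

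\subsection{Multipoles}
A \emph{multipole} at $x$ is a rational function $f_x$ which vanishes at infinity and has its only pole at $c_x$. For $h\in\mathcal H_x$ put
\[
\mathcal U(f_x)h=\Pi_+(e^{-f_x}h),\qquad R(f_x)h=\Pi_-\big(e^{f_x}\mathcal U(f_x)h\big).
\]
Then $h+R(f_x)h=e^{f_x}\mathcal U(f_x)h$. In other words, the graph of $R(f_x)$ consists of functions in $e^{f_x}H_+$.

Suppose that we vary only $R_x$, in $\cZ$ or in $\det(1-\mathcal CA)$, and that the determinant is nonzero at $R_x=0$. It is then multiplied by $\det(1-BR_x)$. Here $Bs$ is the regular part $h$ of the solution with $R_x=0$ and source $e^{q_x}s\,\bp\vartheta_x$. We call $W=\{s+Bs:s\in H_-\}$ the \emph{environment} of $x$.

\begin{lem}\label{tau}
Suppose that $\det(1-BR(f))\ne0$ and $e^{-f}W=e^{\Theta_0}W_*$. Here $\Theta_0$ is holomorphic near $D_x$, and $W_*$ is the graph of a bounded operator $B_*:H_-\to H_+$. Then the derivative of $\log\det(1-BR(f))$ in the direction of a multipole $b$ equals
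\[
-\frac1{2\pi i}\oint_{C_x}b\,d\Theta_0-\Tr_{H_+}(B_*\Pi_-b).
\]
\end{lem}

\begin{proof}
Write $T(\cdot)$ for Toeplitz operators on $H_+$, and $\Pi^W=\Pi_+-B\Pi_-$ for the projection onto $H_+$ along $W$. We have $(1-BR(f))T(e^f)=\Pi^We^f|_{H_+}$, and $T(e^f)$ commutes with $T(b)$. The derivative is therefore the trace of $\Pi^{e^{-f}W}b-T(b)$ on $H_+$. By hypothesis this operator is
\[
e^{T(\Theta_0)}\big(T(b)-B_*\Pi_-b\big)e^{-T(\Theta_0)}-T(b).
\]
Its trace is $\Tr[T(\Theta_0),T(b)]-\Tr(B_*\Pi_-b)$. The first term is the stated contour integral.
\end{proof}

Given multipoles $f_x$, write $\tilde f_x=\vartheta_xf_x$ and $\tilde f=\sum_x\tilde f_x$. On the cell $x$ put $f^\circ=\sum_{y\ne x}f_y$. Define
\[
\mathfrak a(f)=-\frac1{8\pi}\int(\nabla\tilde f)^2-\int\tilde f\,d\mu+\sum_x\mathfrak l_x,\qquad
\mathfrak l_x=\frac1\pi\int\bp\tilde f_x\,(q_x'-2\partial\phi).
\]
Note that $\mathfrak l_x=0$ for large cells.

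\begin{prop}\label{ident}
Take $R_x=R(f_x)$ and $R_x^\sharp=R(f_x^\sharp)$. For a complex measure $\varpi$ on $\Sigma'$, take
\begin{multline}\label{Mx}
M_x(h,h^\sharp)=\int_x|e^{q_x}|^2\,\mathcal U(f_x)h\;\overline{\mathcal U(f^\sharp_x)h^\sharp}\,d\varpi\\
-\int_xw|e^{q_x}|^2(h+\vartheta_xR_xh)\overline{(h^\sharp+\vartheta_xR_x^\sharp h^\sharp)}.
\end{multline}
Then
\[
\cZ=\frac{e^{\mathfrak a(f)+\overline{\mathfrak a(f^\sharp)}}}{n!}
\int|\det v_i(z_j)|^2\prod_je^{f^\circ(z_j)+\overline{f^{\sharp\circ}(z_j)}}\,d\varpi(z_j).
\]
\end{prop}

\begin{proof}
Off the discs, the elements of $\mathcal K$ are the functions $e^{\sum f_x}v$ with $v\in\mathcal P$. For such an element, $e^{q_x}\mathcal U(f_x)h=e^{f^\circ}v$ on $x$. None of them tends to zero at infinity unless $v=0$, so $1-\mathcal CA$ is invertible. The polynomials corresponding to the $\psi_i$ are obtained from the $v_i$ by a unipotent map. Thus the last factor in \eqref{schur} is the stated integral divided by $n!$, by Andr\'eief's identity.

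For $\det(1-\mathcal CA)$, the environment of $x$ is $e^{\Theta_0}H_-$, with $\Theta_0=f^\circ-q_x$. Since $e^{-f_x}H_-=H_-$, Lemma \ref{tau} applies with $B_*=0$. Integrating,
\[
\log\det(1-\mathcal CA)=-\sum_{\{x,y\}}\frac1{2\pi i}\oint_{C_x}f_x\,df_y+\sum_x\frac1{2\pi i}\oint_{C_x}f_x\,dq_x .
\]
This equals $\mathfrak a(f)$ by Stokes' formula, since $\int(\nabla\tilde f_x)^2=0$ by rotational symmetry.
\end{proof}

We use a finite-dimensional space of multipoles in each cell. Fix $m=6$. If $\ell_x=1$, we take the span of $(z-c_x)^{-k}$, $1\le k\le m$. Otherwise, put
\[
K(\eta,\eta')=\frac1{L\,(e^{(\eta'-\eta)/L}-1)},\qquad
H_x[a]=\sum_{k=m}^{m+m_1}a_k\,\ell_x^{k+1}\partial_\eta^kK(\eta,\eta(c_x)),
\]
and let $f_x[a]$ be the principal part of $H_x[a]\circ\eta$ at $c_x$. The integer $m_1$ is fixed in Lemma \ref{field} and depends only on the geometry of the cells.

At distance $r\gtrsim\ell_x$ from the pole,
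\begin{equation}\label{decay}
|\partial^jH_x[a]|\le C_j|a|\,\ell_x^{m+1}r^{-m-1-j}.
\end{equation}
The pole of $H_x$ has no terms of order $\le m$ in $\eta$. Computing a residue, we get
\begin{equation}\label{res}
\Big|\oint_{C_x}H_x[a]\,dh\Big|\le C|a||a'|\Big(\frac{\ell_x\ell_y}{r_{xy}^2}\Big)^m
\end{equation}
for $h=H_y[a']$ with $y\ne x$, and also for $h=\overline{H_y[a'](-\bar\eta)}$.

\section{Estimates of the determinant}

Arbitrary perturbations of a fixed small size in all cells would not give a small system, because the exterior cells contribute at every scale. In large cells we therefore allow only tiny general perturbations, together with multipoles of moderate size. The multipoles will be removed by a conjugation.

For a small cell, the variable is $V_x=(R_x,(R_x^\sharp)^*,M_x)$, and we put $\delta_x=\delta$. For a large cell, put
\[
T_x=\ell_x^{1/4},\qquad\delta_x=e^{-C_0T_x},
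\]
and adjoin the variables $a_x,\overline{a_x^\sharp}$. The perturbation inserted in $\cZ$ at a large cell is
\[
R(f_x[a_x])+R_x,\qquad R(f_x[a_x^\sharp])+R_x^\sharp,\qquad M_x^0+M_x .
\]
Here $M^0_x$ is the form \eqref{Mx} with $f_x=f_x^\sharp=0$ and $\varpi=w_1\,d^2z$. Its trace norm is $O(e^{-c\ell_x^2})$, and we take $\ell_*$ so large that it is less than $\delta_x/4$.

Let $\cB_x$ be the set where the three operators have trace norm less than $\delta_x$ and $|a_x|,|a_x^\sharp|<T_x$. Let $\|V_x\|$ be $|a_x|+|a_x^\sharp|$ plus $\delta_x^{-1}$ times the sum of the trace norms.

We say that zero-free functions $p_n$ on $\prod_x\cB_x$ have \emph{property} (L) if the following holds. Let $V$ be supported in finitely many cells. Let $V^{(n)}\in\prod_x\cB_x$ agree with $V$ in each fixed cell for large $n$. Then each directional derivative of $\log p_n$ at $V^{(n)}$, in the variables of a fixed cell, converges. The limit depends only on $V$ and the direction, and not on $Q$ or $p$.

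\begin{prop}\label{base}
For suitable $C_0,\ell_*,\delta$, the function $\cZ$ has no zeros on $\prod_x3\cB_x$. There is a quadratic form $\mathfrak q$ in the variables $a_x,\overline{a_x^\sharp}$, with blocks $O((\ell_x\ell_y/r_{xy}^2)^m)$, such that $\tilde\cZ=e^{-\mathfrak q}\cZ$ satisfies
\[
\|d_x\log\tilde\cZ\|\le C_*\qquad\text{on }\prod_y\cB_y,\text{ for every }x,
\]
and has property (L).
\end{prop}

\begin{proof}
\emph{Step 1: conjugation.} Let $H=\sum H_x[a_x]$ and $H^\sharp=\sum H_x[a_x^\sharp]$, summed over large cells. Define
\[
\Theta=
\begin{cases}
H(\eta)-\overline{H^\sharp(-\bar\eta)},&t\ge0,\\
\varkappa_0\cdot\big(H(\eta)-\overline{H^\sharp(\eta)}\big),&t<0,
\end{cases}
\]
where the cutoff $\varkappa_0(t/L)$ equals $1$ for $t>-c_1L$ and $0$ for $t<-2c_1L$. Define $\Theta^\sharp$ by interchanging $H$ and $H^\sharp$.

The function $\Theta$ is continuous across $\partial\Sigma$. It is meromorphic outside $\Sigma$, with principal parts $f_x[a_x]$, and bounded at infinity. On $\Sigma$ we have $\Theta+\overline{\Theta^\sharp}=0$. Summing \eqref{decay} over each dyadic scale gives
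\begin{equation}\label{grad}
|\nabla\Theta|+|\nabla\Theta^\sharp|\le C(\ell_*+d)^{-3/4},\qquad
|\Theta+\overline{\Theta^\sharp}|\le Cd\,(\ell_*+d)^{-3/4},
\end{equation}
in $\Sigma''$, outside the circles $C_x$ of the large cells.

Replace $\psi$ by $\psi_*=e^{-\Theta}\psi$ outside the discs $D_x$ of the large cells. In those discs, continue it as $e^{q_x}(h_*+\vartheta_xs_*)$, where $h_*+s_*=e^{-\Theta}(h+s)$. Treat $\psi^\sharp$ in the same way. In a large cell we have $e^\Theta H_+=e^{f_x}H_+$, and hence
\[
s=(R(f_x)+R_x)h\iff s_*=\Pi_-\big(e^{-\Theta}R_xh\big),\qquad h=\Pi_x(e^\Theta\psi_*).
\]
Elsewhere $A$ becomes $e^{-\Theta}Ae^\Theta-\bp\Theta$, and $\bp\Theta$ is supported in $\Sigma$. The form $M$ becomes
\[
M(e^\Theta\psi_*,e^{\Theta^\sharp}\psi_*^\sharp)
+\int w\big(e^{\Theta+\overline{\Theta^\sharp}}-1\big)\psi_*\overline{\psi_*^\sharp}.
\]
By \eqref{grad} and the bounded overlap of the $U_x$, the new system has norm at most
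\[
C\ell_*^{-3/4}+C\sup_{x\text{ large}}\ell_x^Ce^{CT_x}\delta_x+C(\ell_*)\,\delta .
\]
Choose $C_0$, then $\ell_*$, then $\delta$, so that this is small. By Lemma \ref{inv}, the new system has a uniformly bounded inverse. The conjugation identifies the kernels and their pairing, so $\cZ\ne0$.

\emph{Step 2: gradients.} An affine function without zeros in a disc of radius $r$ has logarithmic derivative at most $1/r$ at the centre. This bounds the derivatives of $\log\cZ$ in rank one directions, and hence in all three operator variables, on $\prod2\cB_y$.

Consequently, replacing $(R_x,R_x^\sharp,M_x)$ by $(0,0,-M_x^0)$ in one large cell changes $\log\cZ$ by $O(1)$. By Cauchy's estimate it changes the derivative in $a_x$ by $O(1)$. We make this replacement. The environment of $x$ is then $e^\Theta W_*$, where $W_*$ is its environment in the conjugated system.

We claim that $\|B_*\|\le C$. For a unit vector $s\in H_-$, put $\psi_0=\varkappa\,e^{\cQ}\vartheta_xs$. By \eqref{hardy}, $\|\psi_0\|_\cX\le C$, and the error $e^{\cQ}s\,\bp\varkappa$ is bounded in $\cY$. The solution with source $e^{\cQ}s\,\bp\vartheta_x$ is therefore $\psi_0+\psi_1$, where $\psi_1$ is holomorphic on $x$ and $\|\psi_1\|_\cX+\|\bp\psi_1\|_\cY\le C$. Lemma \ref{inv}(b) proves the claim.

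Lemma \ref{tau}, with $\Theta_0=\Theta-f_x$, shows that the derivative of $\log\cZ$ in the direction $b=f_x[\dot a]$ is
\[
-\frac1{2\pi i}\oint_{C_x}b\,d\Theta+O(|\dot a|).
\]
The same argument applies to $a_x^\sharp$. These contour integrals are the partial derivatives of a quadratic form $\mathfrak q$. Indeed, the coefficients coupling $a$ with $a$ are symmetric by the residue theorem on the cylinder. The mixed term is $-\frac1{2\pi i}\oint_{\partial\Sigma}H\,d\overline{H^\sharp}$, whichever side it is computed from. Off-diagonal blocks are bounded by \eqref{res}, and diagonal blocks are $O(1)$. This proves the gradient bound.

\emph{Step 3: property (L).} By \eqref{grad} and its proof, the cells outside a disc of radius $R$ contribute $O(R^{-3/4})$ to $\nabla\Theta$ on any fixed compact set. Adding constants $c$ and $-\bar c$ to $\Theta$ and $\Theta^\sharp$ does not change the conjugated system.

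Divide sections by $e^{\cQ}$, and multiply $\chi$ by $e^{\bar\cQ}$. By \eqref{flat}, the conjugated systems then converge locally to a system which depends only on $V$. Writing $z=\xi+i\upsilon$, its weights are
\[
\phi=\pi\xi_-^2,\qquad\omega=(1+\xi_+)^{-3},\qquad w=e^{-2\pi\xi^2}1_{\xi<\xi_*}.
\]
A logarithmic derivative of $\cZ$ in a rank one direction of $R_x$ or $M_x$ is a local functional of the solution $\psi$ with a local source. For $R_x^\sharp$ we interchange the roles of $\psi$ and $\psi^\sharp$. These solutions are bounded in the conjugated system, and their weak limits solve the limiting equations. It remains to prove uniqueness for those equations.

Consider first $\bp\psi=0$, $\partial\chi=w\psi$, with $\psi$ and $\chi$ in the limiting spaces. The Fourier transform in $\upsilon$ gives
\[
\hat\psi=c(k)e^{k\xi},\qquad\partial_\xi(e^{k\xi}\hat\chi)=2c(k)e^{2k\xi}w .
\]
Integrability forces $e^{k\xi}\hat\chi\to0$ as $\xi\to-\infty$. If $k>0$, it also forces $c(k)=0$. If $k<0$, it forces $e^{k\xi}\hat\chi\to0$ as $\xi\to+\infty$, and again $c(k)=0$. So $\psi=\chi=0$.

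Weak limits of the solutions in Lemma \ref{inv} provide a right inverse of the limiting $\mathcal D$ with the same bound. The limiting perturbation is small, so uniqueness follows for the perturbed equations too.

Finally, a derivative in $a_x$ is a derivative in a convergent trace class direction of $R_x$. The derivatives of $\mathfrak q$ converge by the decay of its blocks.
\end{proof}

\section{The change of temperature}

Put $\eps=\beta-2$ and $\nu=\Xi_n-\mu$. Up to a constant, the density of the confined gas is
\begin{equation}\label{dens}
|\det v_i(z_j)|^2\prod_jw_1(z_j)\,
\exp\Big(-\eps\sum_j\zeta(z_j)-\frac\eps2\iint_{z\ne z'}\log\frac1{|z-z'|}\,d\nu\,d\nu\Big).
\end{equation}

\subsection{Summable kernels}
Call nonnegative matrices $k_{xy}=k^{(n)}_{xy}$ \emph{summable} if two conditions hold. Their row and column sums are uniformly bounded. For each fixed cell, these sums have tails which are small uniformly in $n$. Products of summable matrices are summable. A linear map or a form is \emph{local} if the norms of its blocks form a summable matrix.

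Let $\Gamma_{xy}=\ell_x\ell_y/r_{xy}^2$ if both cells meet $\{t>-C\}$, for a fixed large $C$, and $\Gamma_{xy}=0$ otherwise. The cells of a given size which meet this set form boundedly many rows along the boundary. Summing scale by scale gives:
\begin{itemize}
\item $r_{xy}^{-m}$, $(\ell_x\ell_y/r_{xy}^2)^m$ and $\ell_x^{-2}\Gamma_{xy}$ are summable;
\item $\Gamma$ is bounded on $\ell^2$, by the Schur test with weights $\ell_x^{1/2}$.
\end{itemize}

\subsection{A Gaussian field}
Let $\varrho$ be a radial mollifier supported in $|z|\le1/4$. A subscript $\varrho$ on a kernel denotes convolution in both variables. Let $G_e$ be the Green function of the exterior of $\Sigma$, with singularity $-\log|z-z'|$, extended by zero. Put $G_0=-\log|z-z'|-G_e$.

For $H$ holomorphic in $t<0$ and vanishing at $t=-\infty$, put
\[
F[H]=\mathcal C\big(1_{t>0}\,\bp H(-\bar\eta)\big).
\]
This function is harmonic off $\partial\Sigma$. Comparing $\bp$-derivatives gives $F[H_x[a]]=\tilde f_x[a]+e_x[a]$. Here $e_x$ vanishes in $\Sigma$ and equals $H_x(-\bar\eta)-H_x(\eta)$ outside $\Sigma\cup D_x$. By \eqref{decay},
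\begin{equation}\label{ex}
|e_x[a]|\le C|a|\,\Gamma_{xy}\qquad\text{on the cell }y.
\end{equation}

\begin{lem}\label{field}
There is a circular complex Gaussian field $f$, linear in independent white noises $\xi_x$ attached to the cells, with the following properties. Locality refers to the $L^2$ norms of the $\xi_x$.
\begin{itemize}
\item[(i)] On neutral measures, $\E f(z)\overline{f(z')}=\frac2\pi G_{0,\varrho}(z,z')$.
\item[(ii)] We have
\[
f=\sum_x\tilde f_x[\alpha_x]+\sum_{\ell_x>1}e_x[\alpha_x]+\sum_{\ell_y=1}b_y .
\]
The maps $\xi\mapsto(\alpha_x)$ and $\xi\mapsto(b_y)$ are local, where $b_y$ has norm $\sup_{\Sigma'}(1+|z-c_y|)^m|b_y(z)|$.
\item[(iii)] $\Delta f$ is supported in unit cells. Its restrictions to them, in the supremum norm, depend locally on $\xi$.
\item[(iv)] The form $\int|\bp f|^2$ is local.
\end{itemize}
Each fixed block converges strongly, with its adjoint, to a limit independent of $Q$ and $p$.
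\end{lem}

\begin{proof}
The Cauchy transform of planar white noise has covariance $-\frac2\pi\log|z-z'|$. Outside $\Sigma$, split the noise into its antiholomorphic part and the orthogonal complement. The latter gives a Dirichlet free field with covariance $\frac2\pi G_e$. The former gives $F[H]$, where
\[
H=\sum_{k\ge1}g_k\,e^{k\eta/L}/\sqrt{\pi k}
\]
and the $g_k$ are independent standard complex Gaussians.

Since $\int_0^\infty t^{2m}e^{-2kt/L}dt$ is proportional to $(L/k)^{2m+1}$, we can realize $H$ as
\[
H(\eta)=c_m\,\partial_\eta^m\int_{\re\eta'>0}K(\eta,\eta')(\re\eta')^m\,\xi^{\rm out}(d\eta'),
\]
with white noise $\xi^{\rm out}$ on the half-cylinder. The same computation shows that $\xi^{\rm out}\mapsto\bp F[H]$ is bounded on $L^2$. Let $\xi^{\rm in}$ be white noise on $\Sigma$, and put
\[
f=\varrho*\big(\mathcal C\xi^{\rm in}+F[H]\big).
\]
Then (i) holds. Let $\xi_x$ consist of the restrictions of the two noises to $x$. The noise beyond $\Sigma'$ is assigned to one outermost cell.

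For $\xi^{\rm in}$ in a cell $y$, let $f_y[\alpha_y]$ be the first $m$ terms of the Laurent expansion at $c_y$. The remainder goes into $b_y$.

For $\xi^{\rm out}$, call $\ell_x^m\partial_\eta^m\int K\sigma$, with $\sigma\in L^2(\eta(x))$, a source of size $\|\sigma\|_2$ in $x$. If $\ell_x>1$, expand $K(\eta,\cdot)$ to order $m_1$ at $\eta(c_x)$. The Taylor polynomial contributes a term $H_x[a]$ with $|a|\le C\|\sigma\|_2$. The rest is $\ell_x^m\partial_\eta^mE$, where $E$ is holomorphic and $O(2^{-m_1}\|\sigma\|_2)$ outside a disc of radius $C\ell_x$.

Multiply $E$ by a cutoff which vanishes on this disc and equals $1$ outside its double. Since $c_0$ is small, nothing changes for $t\le0$. By Cauchy's formula, the rest becomes a sum of sources of size $C2^{-m_1}\|\sigma\|_2$ in boundedly many nearby cells. A source beyond $\Sigma'$ is moved, by a cutoff at $t\approx c_1L/2$, into boundedly many cells of side $\asymp L$.

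Fix $m_1$ large and iterate, leaving alone all sources in unit cells. The resulting Neumann series is local, because the graph of neighbouring cells has bounded degree. It writes $H$ as $\sum H_x[\alpha_x]$ plus sources in unit cells.

Let $H_y$ come from a unit cell. Then $F[H_y]$ differs from $H_y(\eta)$ in the inner collar, and from $H_y(-\bar\eta)$ outside, by a Cauchy integral of $H_y$ over a curve at depth $\asymp L$. That integral is $O(L^{-m-1})$ and also represents $F[H_y]$ deeper inside. Together with the $L^2$ bound above, this shows that $\varrho*F[H_y]$ may be put into $b_y$.

For a cell $x$ with $\ell_x>1$, the measure $\Delta F[H_x]$ lives on $\partial\Sigma$. Its density in a unit cell $y$ is $O(|\alpha_x|\Gamma_{xy})$. Hence $\varrho*F[H_x]-F[H_x]$ is supported within $1/4$ of $\partial\Sigma$ and obeys the same bound. We put its restriction to $y$ into $b_y$. This proves (ii) and (iii).

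At distance more than $1/4$ from $\Sigma$ we have $\bp f=\bp F[H]$. The form $\int|\bp F[H]|^2$ is bounded in $\xi^{\rm out}$, with kernel $O(t^mt'^mr^{-2m-2})$ at distance $r$. It is therefore local. It differs from $\int|\bp f|^2$ by a sum over unit cells of forms in the restrictions of $\bp f$ and $\bp F[H]$. These restrictions depend locally on $\xi$, which proves (iv). The last assertion follows from \eqref{flat}.
\end{proof}

\subsection{Labels}
Fix a small $\kappa>0$. A \emph{label} in the cell $x$ is $I=(\theta;z_1,\dots,z_k)$, where $k\ge0$, $z_i\in x$, and $\theta=(a,\overline{a^\sharp})$ is a pair of multipole coefficient vectors. Let $\pi_x$ be the product of the Gaussian probability measure proportional to $e^{-|\theta|^2/\kappa}$ and the measure $\frac1{k!}\prod w_1(z_i)\,d^2z_i$. Put
\[
\fh(I)=1+\frac{|\theta|^2}\kappa+k^2+\ell_x^2k
+\sum_{i<j}\log^+\frac{\ell_x}{|z_i-z_j|}+\sum_i\log\frac{\ell_x}{\dist(z_i,\partial x)} .
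\]

Each label defines a functional $\lambda_I$ on functions of $V_x$. Evaluate the function at the perturbation of Proposition \ref{ident}, with multipoles $f_x[a],f_x[a^\sharp]$ and $\varpi=\sum u_i\delta_{z_i}$. Then take $\partial_{u_1}\cdots\partial_{u_k}$ at $u=0$.

In a large cell there are two ways of describing this perturbation. If $|\theta|<T_x/2$, we use the variables $(a_x,\overline{a_x^\sharp})=\theta$ and $R_x=R_x^\sharp=0$, and we set $\theta^\flat=\theta$. Otherwise we use $a_x=a_x^\sharp=0$, put the multipoles into $R_x,R_x^\sharp$, and set $\theta^\flat=0$. In either case
\begin{equation}\label{flatq}
(\otimes_x\lambda_{I_x})\cZ=e^{\mathfrak q(\theta^\flat)}(\otimes_x\lambda_{I_x})\tilde\cZ .
\end{equation}

On entire functions of $V_x$ which are rank-affine in the operator variables, we use the norm
\begin{equation}\label{norm}
\|P\|=\sup_{V\in\frac12\cB_x}|P(V)|\,e^{-C_*\|V\|}.
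\end{equation}

\begin{lem}\label{labels}
There are $\kappa_0,C_1>0$, independent of $x$, $n$ and small $\kappa$, such that
\[
\int e^{\kappa_0\fh(I)}\|\lambda_I\|\,\pi_x(dI)\le C_1,\qquad\int\lambda_I\,\pi_x(dI)=\ev_0 .
\]
The first integral remains bounded after insertion of $e^{Ck}$, for any fixed $C$.
\end{lem}

\begin{proof}
Restriction from $\mathcal H_x$ to the cell has geometrically decreasing singular values. Hence $R(f_x[a])$ and the second term of \eqref{Mx} have singular values $s_j\le Ce^{C|\theta|-cj}$.

Expand these operators into rank one terms. A rank-affine function is affine in each coefficient. Cauchy's estimate with radii $c\delta_x/j^2$ bounds its value by $\|P\|$ times
\[
C\prod_j(1+Cj^2s_j/\delta_x)\le\exp C\big(1+|\theta|+\log\delta_x^{-1}\big)^2 .
\]
This is at most $Ce^{C|\theta|^2}$ for small cells. The same holds for large cells when $|\theta|\ge T_x/2$, since $\log\delta_x^{-1}=C_0T_x$. In the remaining case the point lies in $\frac12\cB_x$, and the cost is only $Ce^{C|\theta|}$.

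Each derivative in $u_i$ costs a further factor $Cke^{C|\theta|}|e^{q_x(z_i)}|^2/\delta_x$, again by Cauchy's estimate. Now polarize, evaluating $h$ at $z_i$ and $h^\sharp$ at independent points $z_i^\sharp$, and leave out the factors $e^{q_x}$. The same bound holds within distance $c\ell_x$ of the cell. The result is holomorphic in each $z_i$ and $\overline{z_i^\sharp}$. It vanishes when two of the $z_i$, or two of the $z_i^\sharp$, coincide, because the corresponding directions then span operators of rank one.

Jensen's inequality, applied in one variable after another on discs of radius $c\ell_x$, thus gains the factor
\[
\prod_{i<j}\min\Big(1,\frac{C|z_i-z_j|}{\ell_x}\Big)^2
\le\exp\Big(Ck-ck^2-c\sum_{i<j}\log^+\frac{\ell_x}{|z_i-z_j|}\Big).
\]
For the last inequality, divide the cell into boundedly many small squares and count the pairs lying in the same square.

Finally, $|e^{q_x}|^2w_1\le Ce^{-c\ell_x^2}$, which absorbs $1/\delta_x$ and the area of the cell. The factor $e^{C|\theta|k}$ is absorbed by $e^{-ck^2}$ and $e^{C|\theta|^2}$. This proves the bounds.

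For fixed $\theta$, integration over the particles is the Taylor series in $\varpi$ of evaluation at $\varpi=w_1\,d^2z$. That evaluation is holomorphic in $\theta$, in either description. Its average over each sphere $|\theta|=\text{const}$ is therefore $\ev_0$.
\end{proof}

\subsection{The representation}

\begin{prop}\label{rep}
Let $\kappa$ be small and $|\eps|\le\kappa^2$. There are functions $J_x(I_x)$ and $J_{xy}(I_x,I_y)$ such that the integral of $e^{\Xi_n(g)}$ against \eqref{dens}, multiplied by a constant independent of $g$, equals
\begin{equation}\label{main}
\int\exp\Big(\sum_jg(z_j)+\sum_xJ_x+\sum_{\{x,y\}}J_{xy}\Big)\,(\otimes_x\lambda_{I_x})\tilde\cZ\;\prod_x\pi_x(dI_x).
\end{equation}
For a summable matrix $k$, all sets $Y$ of cells and all labels,
\begin{equation}\label{Jb}
\sum_{x\in Y}|J_x|+\sum_{\{x,y\}\subset Y}|J_{xy}|\le C\kappa\sum_{x\in Y}\fh(I_x),\qquad
|J_{xy}|\le C\kappa\,k_{xy}\fh(I_x)\fh(I_y).
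\end{equation}
Each $J_x$ and $J_{xy}$ converges pointwise to a limit independent of $Q$ and $p$.
\end{prop}

\begin{proof}
Write $-\log|z-z'|=G_{0,\varrho}+G_{e,\varrho}+U$. Here $U$ is supported in $|z-z'|\le1/2$ and has a logarithmic singularity.

\emph{Step 1: the direct terms.} We put the terms of \eqref{dens} involving $\zeta$, $G_{e,\varrho}$ and $U$ directly into the $J$'s. The one-particle terms are $O(|\eps|\ell_x^2k)$. For cells which do not touch, the kernel is $O(\Gamma_{xy})$, so \eqref{Jb} follows from the two properties of $\Gamma$. For equal or touching cells, the kernel is $O(1+\log^+(\ell_x/|z-z'|))$.

To treat distinct touching cells, consider a dyadic scale $s\le\ell_x$. The number of mixed pairs at distance less than $s$ is at most $C\sum_DN_D^2$. Here $D$ runs over the squares of side $s$ in either cell lying within $2s$ of its boundary, and $N_D$ counts the particles in $D$. Write $N_D^2=2\binom{N_D}2+N_D$ and sum over $s$. The mixed logarithmic energy is then at most $C(\fh(I_x)+\fh(I_y))$, as required.

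\emph{Step 2: the Gaussian integral.} Put $\gamma^2=-\pi\eps/4$, so that $|\gamma|\le\kappa$. By Lemma \ref{field}(i), the remaining factor of \eqref{dens} is a constant times $\E\exp(\gamma\,\nu(f+\bar f))$.

The covariance in (i) is real. Thus $f+\bar f$ and $f-\bar f$ are independent, modulo constants. At the price of another constant, we may replace the exponent by
\begin{equation}\label{gauge}
\gamma\,\nu(f+\bar f)-\frac{\gamma^2}{8\pi}\int\big(\nabla(f-\bar f)\big)^2 .
\end{equation}
The added term cancels the nonlocal part of $\mathfrak a$. To see this, let $\tilde f=\sum\tilde f_x[\alpha_x]$. Apply Proposition \ref{ident} with $\theta_x=(\gamma\alpha_x,\gamma\overline{\alpha_x})$, and compare its exponent with \eqref{gauge}. The difference is
\[
\gamma(X+\bar X)+\frac{\gamma^2}{8\pi}(Y+\bar Y)+\frac{\gamma^2}\pi\int|\bp f|^2,
\]
where $\mathfrak l_x$ is evaluated at $\alpha_x$ and
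\[
X=\nu(f-\tilde f)+\sum_x\sum_{z_j\in x}\tilde f_x(z_j)-\sum_x\mathfrak l_x,\qquad
Y=\int(f-\tilde f)\,\Delta(f+\tilde f).
\]

The form $Y$ is local in $\xi$. Indeed, $f-\tilde f=\sum e_x+\sum b_y$. The terms containing $b_y$ have kernel $O(r^{-m})$. The terms pairing $e_x$ with a Laplacian supported in a unit cell are covered by \eqref{ex} and Lemma \ref{field}(iii). For distinct cells of side greater than $1$, the integral $\int e_x\Delta\tilde f_y$ is a constant multiple of $\oint_{C_y}H_y\,dH_x$, which is bounded by \eqref{res}. Diagonal terms are bounded.

The linear form $X$ is a sum of contributions from the cells. The contribution of $k$ particles in $x$ has blocks bounded by $k$ times the product of $r_{xy}^{-m}+\Gamma_{xy}+\delta_{xy}$ with a summable matrix. The contributions of $\mu$ and $\mathfrak l_x$ are local, since $e_x$ vanishes on $\Sigma$.

\emph{Step 3: eliminating the noise.} For fixed particles, the expression in Proposition \ref{ident} is an entire function $P(\theta)$ of growth $C_ne^{C|\theta|^2}$. We use the reproducing formula
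\[
P(\theta^0)=\int e^{\theta^0\cdot\bar\theta/\kappa}P(\theta)\,d\pi(\theta),\qquad\theta^0=(\gamma\alpha,\gamma\bar\alpha),
\]
where $\pi$ is the Gaussian part of $\prod\pi_x$. By Proposition \ref{ident}, $P(\theta)=(\otimes\lambda_{I_x})\cZ$ when the labels carry $n$ particles in total. Otherwise $(\otimes\lambda_{I_x})\cZ$ vanishes.

Now integrate out $\xi$. All integrals converge absolutely for small $\kappa$. The quadratic part of the exponent is $\gamma^2$ times a local form, and is trace class for fixed $n$. The resulting covariance is local, by a Neumann series.

We obtain a constant times the exponential of a quadratic expression in the linear coefficients. Its terms involve one or two labels. Each factor carries $\gamma$, multiplied by $|\theta_x|/\kappa$, by a particle number, or by a bounded background term. The kernels between particle numbers and the $\theta_x$ are bounded on $\ell^2$, which gives the first bound in \eqref{Jb}. They are summable after division by $\ell_x^2$ at each particle index, which gives the second. Background terms contribute only to the $J_x$.

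Finally we use \eqref{flatq}. The term $\mathfrak q(\theta^\flat)$ also satisfies \eqref{Jb}. Convergence of the $J$'s follows from \eqref{flat}, Lemma \ref{field} and the uniform smallness of tails.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\subsection{Separating the couplings}
Adjoin to each cell a dummy label $\emptyset$, on which all $J_{xy}$ vanish. For complex measures $\ft_x$ on the ordinary labels, put $\|\ft_x\|=B^{-1}\int e^{\kappa_0\fh/2}d|\ft_x|$ and
\[
Z_{\rm cl}(\ft)=\int e^{\sum_{\{x,y\}}J_{xy}}\prod_x\Big(\ft_x+\big(1-{\textstyle\int}d\ft_x\big)\delta_\emptyset\Big)(dI_x).
\]
This function is affine in each $\ft_x$. By Lemma A.1, for any $B$ and sufficiently small $\kappa$, it has no zeros for $\|\ft_x\|<3$ and has property (L).

Include $\ft_x$ in the variable $V_x$. Add $\|\ft_x\|$ to the norm, add the condition $\|\ft_x\|<1$ to the definition of $\cB_x$, and keep the notation \eqref{norm}. We may assume $C_*\ge1$. Then $p_n=\tilde\cZ\,Z_{\rm cl}$ is zero-free on $\prod\cB_x$, has property (L), and satisfies
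\begin{equation}\label{G}
\|d_x\log p_n\|\le C_*\qquad\text{for all }x.
\end{equation}

Consider functions $P(V_x)$ which are entire, rank-affine in the operator variables, and given in $\ft_x$ by a constant plus an integral against $\ft_x$. This class is preserved by differentiation in the other cells and by the functionals of the other cells. Put
\[
\Lambda_x^gP=\int e^{J_x(I)+\sum_ig(z_i)}\,\lambda_I\big(P|_{\ft_x=\delta_I}\big)\,\pi_x(dI),\qquad\Lambda_x=\Lambda_x^0 .
\]
Then \eqref{main} equals $(\otimes_x\Lambda_x^g)p_n$.

Since $P$ is affine in $\ft_x$, replacing $\ft_x=\delta_I$ by $\ft_x=0$ costs at most $CB^{-1}e^{\kappa_0\fh(I)/2}\|P\|$. Lemma \ref{labels} and \eqref{Jb} give $\|\Lambda_x-\ev_0\|\le CC_1(B^{-1}+\kappa)$. Choose $B$ large and then $\kappa$ small, so that
\[
\|\Lambda_x-\ev_0\|\le1/6 .
\]
We take $\eps_Q=\kappa^2$. All the constants can be chosen uniformly in $p\in\partial S$. For $|\tau|\le2$ put $\Lambda_x^\tau=\ev_0+\tau(\Lambda_x-\ev_0)$.

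\subsection{A convexity lemma}

\begin{lem}\label{convex}
Let $P$ and $P_1$ belong to the class above. Suppose that $P$ has no zeros on $\cB_x$ and $\|d\log P\|\le C_*$ there. Then $|\Lambda_x^\tau P/P(0)-1|\le1/3$, and
\[
\frac{\Lambda_x^\tau P_1}{\Lambda_x^\tau P}\in\overline{\operatorname{conv}}\,\Big\{\frac{P_1(V)}{P(V)}:V\in\cB_x\Big\}.
\]
\end{lem}

\begin{proof}
We have $|P(V)|\le|P(0)|e^{C_*\|V\|}$, so $\|P\|\le|P(0)|$. This gives the first assertion. Put $u=P_1/P$ and apply $\Lambda_x^\tau$ to $P_1-u(0)P=P\cdot(u-u(0))$, which vanishes at $0$. We get
\[
\Big|\frac{\Lambda_x^\tau P_1}{\Lambda_x^\tau P}-u(0)\Big|
\le\frac12\sup_{\frac12\cB_x}|u-u(0)|
\le\sup_{\cB_x}\re\big(e^{i\alpha}(u-u(0))\big)
\]
for every real $\alpha$. The last step is the Borel--Carath\'eodory inequality on complex lines through $0$. Thus every closed half-plane which contains the range of $u$ also contains the quotient.
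\end{proof}

For a set $X$ of cells, let $p^\tau_{n,X}$ be obtained from $p_n$ by applying $\Lambda_x^\tau$ for all $x\notin X$. Apply Lemma \ref{convex} to one cell at a time, with $P_1$ a directional derivative of $P$ in a remaining cell. The bound \eqref{G} is preserved at each step, without loss. We conclude:

\medskip
\noindent$(*)$ \emph{The function $p_{n,X}^\tau$ has no zeros on $\prod_{x\in X}\cB_x$. Each directional derivative of its logarithm at $V$ lies in the closed convex hull of the corresponding derivatives of $\log p_n$ at the points $(V,V')$, with $V'\in\prod_{x\notin X}\cB_x$.}
\medskip

With $X=\emptyset$ and $\tau=1$, this shows that the denominator of $\mathcal L_n$ does not vanish. Hence $\mathcal L_n$ is holomorphic in $\beta$. If $X$ is a finite set of cells covering the support of $g$, then
\begin{equation}\label{ratio}
\mathcal L_n(\beta,g)=\frac{(\otimes_{x\in X}\Lambda_x^g)\,p^1_{n,X}}{(\otimes_{x\in X}\Lambda_x)\,p^1_{n,X}} .
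\end{equation}
Divide numerator and denominator by $p^1_{n,X}(0)$. The numerator is then bounded, by Lemma \ref{labels} and \eqref{G}. The denominator has modulus at least $(2/3)^{|X|}$. This proves the boundedness in Theorem \ref{T3}.

\subsection{Conclusion of the proof}
For finite $X$ and $V\in\prod_{x\in X}\cB_x$, put
\[
\mathcal F_{n,X}(\tau,V)=\log\frac{p_{n,X}^\tau(V)}{p_{n,X}^\tau(0)} .
\]
This is holomorphic for $|\tau|<2$ and bounded uniformly in $n$. We show by induction on $k$ that its $k$-th Taylor coefficient in $\tau$ converges, for every $X$ and $V$. For $k=0$ this is property (L).

Let $k\ge1$ and $X'\supset X$, and extend $V$ by zero. Then
\[
\frac{p^\tau_{n,X}(V)}{p^\tau_{n,X'}(V)}
=1+\sum_{\emptyset\ne Y\subset X'\setminus X}\tau^{|Y|}\,
\frac{\big(\otimes_{x\in Y}(\Lambda_x-\ev_0)\big)p^\tau_{n,X'}(V,\cdot)}{p^\tau_{n,X'}(V)} ,
\]
where the variables outside $X\cup Y$ are set to zero. Every term of the sum carries a factor $\tau$. The $k$-th coefficient of $\mathcal F_{n,X}-\mathcal F_{n,X'}$ therefore involves only coefficients of $\mathcal F_{n,X'}$ of order less than $k$, and these converge.

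The corresponding coefficients of $p^\tau_{n,X'}/p^\tau_{n,X'}(0)$ converge also outside the balls in the operator and measure variables, by Vitali's theorem and the estimates in Lemma \ref{labels}. The data defining the $\Lambda_x$ converge by \eqref{flat}. Dominated convergence thus shows that the $k$-th coefficient of $\mathcal F_{n,X}-\mathcal F_{n,X'}$ converges.

On the other hand, $(*)$ and property (L), integrated along the segment from $0$ to $V$, give
\[
\lim_{X'\uparrow}\ \limsup_{n\to\infty}\ \sup_{|\tau|\le2}\big|\mathcal F_{n,X'}(\tau,V)-\mathcal F_{n,X'}(0,V)\big|=0,
\]
as $X'$ exhausts the cells. Indeed, a failure would give points $V^{(n)}$, agreeing with a point of the segment on larger and larger sets, which violate (L). By Cauchy's estimate, the $k$-th coefficient of $\mathcal F_{n,X'}$ is arbitrarily small for large $X'$ and $n$. The $k$-th coefficients of $\mathcal F_{n,X}$ therefore form a Cauchy sequence. This completes the induction.

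It follows that $\mathcal F_{n,X}(1,V)$ converges, and so does \eqref{ratio}.

Given two potentials and boundary points, choose constants which work for both. Apply the argument to the sequence which alternates between the two models. All the local limits used above are the same for both, so this sequence converges too. The two limits thus agree near $\beta=2$, and Theorem \ref{T3} is proved. \qed

\section*{Appendix: the classical partition function}

\begin{lemA}
For every $B$ and all sufficiently small $\kappa$, the function $Z_{\rm cl}$ has no zeros for $\|\ft_x\|<3$, and it has property (L).
\end{lemA}

\begin{proof}
The measure in each cell has total mass one. Expanding $\prod(1+(e^{J_{xy}}-1))$ writes $Z_{\rm cl}$ as a sum, over families of disjoint sets $Y$ with $|Y|\ge2$, of products of the activities
\[
\mathcal A(Y)=\int\sum_{\mathcal G\text{ connected on }Y}\ \prod_{\{x,y\}\in\mathcal G}(e^{J_{xy}}-1)\prod_{x\in Y}\ft_x(dI_x).
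\]
By Penrose's tree-graph identity \cite{P}, the integrand has modulus at most $e^{\sum|J_{xy}|}\sum_{\mathcal T}\prod_{\mathcal T}|J_{xy}|$. Here $\mathcal T$ runs over the trees on $Y$. Use \eqref{Jb} and $\fh^j\le C^jj!\,e^{\kappa_0\fh/4}$. For small $\kappa$ we get
\[
|\mathcal A(Y)|\le(3B)^{|Y|}\sum_{\mathcal T}\prod_{\{x,y\}\in\mathcal T}C\kappa k_{xy}\prod_{x\in Y}\deg_{\mathcal T}(x)! .
\]
Root the tree at a given cell and sum from the leaves inward. The children of a vertex are unordered, so a vertex with $j$ children contributes at most $CB(j+1)(C\kappa)^j$. Hence
\[
\sum_{Y\ni x}|\mathcal A(Y)|e^{2|Y|}\le CB^2\kappa\le1
\]
when $\kappa$ is small.

Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} states that $Z_{\rm cl}\ne0$ and that $\log Z_{\rm cl}$ is a sum over clusters of the sets $Y$. Moreover, the clusters containing a given cell have total absolute weight at most $1$, even after multiplication by the exponential of their total size.

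Clusters of large size thus contribute little. Clusters of bounded size which contain a fixed cell and leave a large disc also contribute little, by the uniform tails of $k$. The remaining terms are finite in number and converge by Proposition \ref{rep} and dominated convergence. Cauchy's estimate in $\ft_x$ transfers these statements to the derivatives, which proves (L).
\end{proof}

\end{document}
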